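\documentclass[10pt]{amsart}
\usepackage{amsthm, amssymb, amscd, mathptmx}

\newcommand{\C}{\mathbb C}
\newcommand{\Pe}{\mathbb P}
\newcommand{\Oh}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\renewcommand{\L}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\lra}{\longrightarrow}
\newcommand{\lma}{\longmapsto}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem*{Main}{Main Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
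\theoremstyle{remark}
\newtheorem{Obs}[Thm]{Observation}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Rem*}{Remark}

\title[A Steinberg theorem for moduli of bundles]{A Steinberg theorem for the moduli of bundles on a curve and the singularities of theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every curve, every simple simply connected group and every positive characteristic, we prove that the Frobenius direct image of the Steinberg line bundle on the stack of parabolic bundles is a tautological vector bundle, and we compute its character. The method gives the optimal bound for the $F$-pure thresholds of generalized theta divisors. It also shows that the boundary and the theta divisor of the Hilbert compactification form a log canonical pair.
\end{abstract}

\maketitle

\section*{Introduction}
Let $G$ be a simple, simply connected group over an algebraically closed field $k$ of characteristic $p>0$. Let $q=p^e$, and write $F$ for the $e$-th power of the absolute Frobenius morphism. A basic fact about the flag variety $G/B$ is the identity of Andersen \cite{And} and Haboush \cite{Hab},
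$$
F_*\L\bigl((q-1)\rho\bigr)\quad\cong\quad \St\otimes\Oh_{G/B},
$$
where $\St$ is the Steinberg module. The line bundle on the left is characterized by having degree $q-1$ on every Schubert line. For odd $p$, it is $\omega^{(1-q)/2}$.

We are interested in the corresponding question for moduli of $G$-bundles on a curve. Frobenius methods were brought to these spaces by Mehta and Ramadas \cite{MR}, who proved Frobenius splitting in rank two for a generic curve by degenerating the curve. Sun and Zhou \cite{SZ} treated parabolic vector bundles of any rank after reduction modulo large primes. Here, we describe a Frobenius direct image itself, with no assumption on the curve or on the prime.

Let $C$ be a smooth projective curve of genus $g$ with distinct points $x_1,\dots,x_m$, $m\ge 1$. Let $\X$ be the stack of $G$-bundles on $C$ with a reduction to a Borel subgroup at each $x_i$. Every marked point and every simple affine root define a $\Pe^1$-fibration of $\X$, and we call its fibres \emph{lines}. A \emph{Steinberg line bundle} is a line bundle of degree $q-1$ on all lines. For odd $p$, the bundle $\omega_\X^{(1-q)/2}$ is one.

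If $D\subset C$ is a finite subscheme, the trivializations of a bundle along $D$ form a torsor under the algebraic group $G(\Oh_D)$. A representation $W$ of that group therefore defines a vector bundle on $\Bun_G(C)$, and hence on $\X$, which we call \emph{tautological}. Finally, let $T\subset G$ be a maximal torus, and define the contraction of a formal character of $T$ by
$$
\varphi_q\Bigl(\sum_\lambda n_\lambda e^\lambda\Bigr)\quad:=\quad\sum_\lambda n_{q\lambda}e^\lambda .
$$

\begin{Main}
Let $\L$ be a Steinberg line bundle on $\X$.

{\rm i)} We have $R^iF_*\L=0$ for $i>0$. There are a finite subscheme $D\subset C\setminus\{x_1,\dots,x_m\}$ and a representation $W$ of $G(\Oh_D)$, such that $F_*\L$ is the tautological bundle defined by $W$.

{\rm ii)} If $2g-2+m\ge 0$, the character of $W$ as a representation of $G\subset G(\Oh_D)$ is
$$
\ch W\quad=\quad q^{\,g\cdot\rk G}\cdot\varphi_q\bigl((\ch\St)^{2g-2+m}\bigr).
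$$

{\rm iii)} Let $s\neq0$ be a section of a line bundle on $\X$ which has degree less than $q$ on all lines. Then, $s\notin\m_z^{[q]}$ for every point $z$. In particular, a divisor of level $\ell$ on $\Bun_G(C)$ has $F$-pure threshold at least $1/\ell$ everywhere.

{\rm iv)} Every effective divisor of level one on $\Bun_G(C)$ is strongly $F$-regular. In particular, it is normal.
\end{Main}

\begin{Rem*}
i) By the projection formula, the Andersen--Haboush identity takes the form
$$
H^i(\X,\L\otimes F^*\mathcal M)\quad\cong\quad H^i(\X,\W\otimes\mathcal M)
$$
for every vector bundle $\mathcal M$, where $\W$ is the tautological bundle of $W$. The formula in ii) shows that $W$ is, in general, not trivial. Thus, the Frobenius morphism singles out finitely many further points of the pointed curve.

ii) Part i) rests on a classification. A vector bundle on $\Bun_G(C)$ which is trivial on the Hecke lines at a \emph{single} point of $C$ is tautological (Theorem~\ref{taut}). The closest earlier result is that of Biswas and G\'omez \cite{BG}, who showed that a bundle on a complex moduli space of vector bundles which is trivial on \emph{all} Hecke curves is trivial.

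iii) For principally polarized abelian varieties, the theorems which correspond to iii) and iv) over $\C$ are due to Koll\'ar \cite{Kol} and to Ein and Lazarsfeld \cite{EL}. Hacon \cite{Hac} proved the analogue of the threshold bound in characteristic $p$. The bound in iii) is attained by $\ell$ times a divisor of level one. Singularities of determinantal theta divisors in higher rank were studied in \cite{Las} and \cite{CT}. The idea of bounding thresholds with covering families of rational curves is due to Hwang \cite{Hw}. Our local computation for iv) is akin to those for square-free polynomials in \cite{BMW}.
\end{Rem*}

Parts iii) and iv) do not use that $C$ is smooth in an essential way. This makes them applicable to Schmitt's Hilbert compactification \cite{Sch} of the universal moduli space of semistable vector bundles, whose points are honest vector bundles on semistable curves. In the last section, we work over $\C$ and prove, for every rank $r\ge2$, that its boundary plus its theta divisor is log canonical and that the theta divisor has canonical singularities. This is a higher rank counterpart to Alexeev's theorem on compactified Jacobians \cite{Al}.

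\subsection*{Notation}
Stacks are algebraic, locally of finite type over $k$, and have affine diagonal. Points are $k$-points. A \emph{chart} of a smooth stack is a smooth morphism to it from a smooth variety. For an ideal $\m$, we let $\m^{[q]}$ be the ideal generated by the $q$-th powers of its elements. The Borel subgroup $B\supset T$ corresponds to the negative roots, and $u_\beta\colon\mathbb G_a\lra G$ is the root subgroup of the root $\beta$. The $e$-th Frobenius kernel of a group $H$ is written $H_e$.

\section{Preliminaries}

\subsection{Stacks which are connected by lines}
The characteristic of $k$ is arbitrary in this subsection.

\begin{Def}
A \emph{system of lines} on a smooth stack $\X$ is a finite family of representable, smooth and proper morphisms $\pi_\alpha\colon\X\lra\X_\alpha$ with fibres $\Pe^1$, called lines, such that any two points of $\X$ are joined by a chain of lines. A set of points is \emph{saturated}, if it contains every line which it meets.
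\end{Def}

A stack with a system of lines is irreducible. So, a line bundle $\L$ has the same degree $d_\alpha(\L)$ on all fibres of $\pi_\alpha$. We will use the following many times.

\begin{Obs}\label{sat}
A saturated set is empty or consists of all the points of $\X$.
\end{Obs}

\begin{Ex}\label{ex}
Let $C$ be a connected, reduced, projective curve. Let $x_1,\dots,x_m$ be distinct smooth points, with at least one on every component, so that $C^\circ:=C\setminus\{x_1,\dots,x_m\}$ is affine.

i) Let $\X$ be the stack of $G$-bundles on $C$ with $B$-reductions at the $x_i$. It is smooth. For $\alpha=(x_i,a)$, with $a$ a simple affine root, define $\X_\alpha$ by replacing the Iwahori subgroup at $x_i$ with the minimal parahoric subgroup which belongs to $a$ (cf.\ \cite{Hei}). Every $G$-bundle is trivial on $C^\circ$, by \cite{DS} for smooth curves and by \cite{BF} in general. Hence, the product of the affine flag varieties at the $x_i$ surjects onto the points of $\X$. By the Bruhat decomposition, any two points of that product are joined by a chain of lines. So, the $\pi_\alpha$ form a system of lines.

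ii) Fix $r\ge 2$ and a line bundle $\Lambda$ on $C$. Let $\Bun_{r,\Lambda}(C)$ be the stack of vector bundles $\E$ of rank $r$ with an isomorphism $\det\E\cong\Lambda$. Define $\X$ by adding full flags at the $x_i$. The flag at $x_i$ is the same as a chain of lattices $(\E_j)_{j\in\mathbb Z}$ with $\E_0=\E$ and $\E_{j+r}=\E_j(x_i)$. Forgetting the lattices with index congruent to $j$ modulo $r$ is a fibration with fibre $\Pe(\E_{j+1}/\E_{j-1})$. By Serre's splitting theorem, $\E_{|C^\circ}\cong\Oh^{r-1}\oplus\Lambda_{|C^\circ}$, and this isomorphism may be chosen to respect the determinants. As in i), we get a system of lines.
\end{Ex}

In i), the lines which belong to the finite simple roots are contracted in $\Bun_G(C)$. The images of the remaining lines at $x_i$ are the \emph{Hecke lines at $x_i$}. If $C$ is irreducible, the \emph{level} of a line bundle or a divisor on $\Bun_G(C)$ is its degree on the Hecke lines.

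\begin{Lem}\label{prime}
Let $\Theta$ be an effective divisor on a stack with a system of lines, and assume $\sum_\alpha d_\alpha(\Theta)=1$. Then, $\Theta$ is a prime divisor.
\end{Lem}
\begin{proof}
The degrees of a prime divisor are non-negative, because the fibres of each $\pi_\alpha$ cover $\X$. They are not all zero, for otherwise the divisor would be saturated.
\end{proof}

Given a point $z$ and a word $\alpha_1,\dots,\alpha_l$, set $Z_0:=z$ and $Z_j:=Z_{j-1}\times_{\X_{\alpha_j}}\X$. We map $Z_j$ to $\X$ by the second projection. In Example~\ref{ex}, these are the Bott--Samelson varieties.

\begin{Lem}\label{BS}
A vector bundle $\W$ on $\X$ which is trivial on all lines has trivial pullback to $Z_l$.
\end{Lem}
\begin{proof}
The bundle $\W$ is a pullback from $\X_{\alpha_j}$. So, its pullback to $Z_j$ is also the pullback, via $Z_j\lra Z_{j-1}$, of its pullback to $Z_{j-1}$. Now, use induction.
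\end{proof}

\subsection{The Frobenius morphism of a smooth stack}\label{frob}
From now until the end of Section~2, the characteristic is $p>0$. Let $U\lra\X$ be a chart and $U':=U\times_{\X,F}\X$. The relative Frobenius morphism $U\lra U'$ is finite and faithfully flat, and its composition with $U'\lra U$ is the Frobenius morphism of $U$. Therefore, $F\colon\X\lra\X$ is flat and quasi-compact.

If the stabilizers are not \'etale, $F$ is not representable, and there may be higher direct images. For a coherent sheaf $\mathcal G$, the sheaves $R^iF_*\mathcal G$ are coherent all the same. Indeed, they are computed on $U$ by the \v Cech complex of $U\lra U'$, and all the products $U\times_{U'}\dots\times_{U'}U$ are finite over $U$.

Conditions on singularities at a point $z$ are understood on a chart. The completed local rings of two charts differ only by power series variables, so the following notions do not depend on the chart. First, there is the condition $s\in\m_z^{[q]}$ for a section $s$ of a line bundle. The \emph{$F$-pure threshold} of $s$ at $z$ is the limit, for $q\to\infty$, of $\max\{\,\nu\,|\,s^\nu\notin\m_z^{[q]}\,\}/q$. Second, there is strong $F$-regularity of a divisor, for which we have the following criterion.

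\begin{Prop}[Glassbrenner \cite{Gl}]\label{Glass}
Let $(R,\m)$ be the local ring of a smooth variety at a point, and let $f\in\m$ define a reduced divisor. Suppose that $c\in R$ lies in no minimal prime of $(f)$ and that $(R/f)[1/c]$ is regular. Then, $R/f$ is strongly $F$-regular, if and only if $cf^{q-1}\notin\m^{[q]}$ for some power $q$ of $p$.
\end{Prop}

\subsection{The Steinberg module}
The following facts may be found in \cite{Jan}, Chapters II.3, II.9, and II.10. The module $\St=H^0(G/B,\L((q-1)\rho))$ has the character
$$
\sigma\quad:=\quad\prod_{\beta>0}\frac{e^{q\beta/2}-e^{-q\beta/2}}{e^{\beta/2}-e^{-\beta/2}} .
$$
It is injective over $G_e$, and so is its tensor product with any module. As a module over $G_eT$, it is $\ind_{B_eT}^{G_eT}k_{(q-1)\rho}$. As a module over $B_eT$, it is $\ind_T^{B_eT}k_{-(q-1)\rho}$. The next formula is known in the theory of Frobenius contraction (cf.\ \cite{GK}).

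\begin{Lem}\label{contr}
For every finite dimensional $G$-module $N$, there is an isomorphism of $T$-modules $(\St\otimes\St\otimes N)^{G_e}\cong N^{T_e}$.
\end{Lem}
\begin{proof}
By the tensor identity and Frobenius reciprocity,
$$
(\St\otimes\St\otimes N)^{G_e}\ \cong\ (k_{(q-1)\rho}\otimes\St\otimes N)^{B_e}\ \cong\ \bigl(\ind_T^{B_eT}N\bigr)^{B_e}\ \cong\ N^{T_e}.\qedhere
$$
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Local freeness of the direct images}

\begin{Prop}\label{free}
Let $\X$ carry a system of lines, and let $\L$ be a line bundle with $d_\alpha(\L)=q-1$ for all $\alpha$. Then, every $R^iF_*\L$ is a vector bundle which is trivial on all lines.
\end{Prop}
\begin{proof}
Fix $\alpha$, and write $\pi:=\pi_\alpha$. Factor $F$ through the relative Frobenius morphism $\Phi$ of $\pi$:
$$
\begin{CD}
\X @>\Phi>> \X' @>F'>> \X\\
@V\pi VV @V\pi' VV @VV\pi V\\
\X_\alpha @= \X_\alpha @>F>> \X_\alpha .
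\end{CD}
$$
The right hand square is cartesian, and $\Phi$ is finite and flat of degree $q$. On a fibre, $\Phi$ is the map $t\lma t^q$, and $\Phi_*\Oh_{\Pe^1}(q-1)$ is free with basis $1,t,\dots,t^{q-1}$. Hence, $\Phi_*\L\cong\pi'^*\pi_*\L$. Flat base change gives
$$
R^iF_*\L\quad\cong\quad R^iF'_*\,\pi'^*(\pi_*\L)\quad\cong\quad\pi^*R^iF_*(\pi_*\L).
$$
So, the coherent sheaf $R^iF_*\L$ is a pullback along every $\pi_\alpha$. The set of points at which its fibre has a given dimension is, therefore, saturated. By \ref{sat}, the fibre dimension is constant. Since $\X$ is reduced, the sheaf is locally free.
\end{proof}

For the next two subsections, $C$ is smooth and $\X$ is as in the introduction. Let $b\colon\X\lra\Bun_G(C)$ be the projection. Its fibres are copies of $(G/B)^m$, which is the birational image of a Bott--Samelson variety. By Lemma~\ref{BS} and the projection formula, $R^iF_*\L$ is trivial on these fibres. The structure sheaf of $G/B$ has no higher cohomology, so
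$$
R^iF_*\L\quad\cong\quad b^*\W^i
$$
for vector bundles $\W^i$ on $\Bun_G(C)$. They are trivial on the Hecke lines at $x_1,\dots,x_m$.

\subsection{Bundles which are trivial on Hecke lines}
The following theorem, applied to $\W^0$, proves the second assertion of Part i).

\begin{Thm}\label{taut}
Let $\W$ be a vector bundle on $\Bun_G(C)$. Call $y\in C$ \emph{good}, if $\W$ is trivial on all Hecke lines at $y$. Assume that $x_1,\dots,x_m$ are good, $m\ge1$. Then, $\W$ is the tautological bundle of a representation of $G(\Oh_D)$, for some finite subscheme $D\subset C\setminus\{x_1,\dots,x_m\}$.
\end{Thm}
\begin{proof}
Write $x:=x_1$. Let $E_0$ be the trivial bundle and $W$ the fibre of $\W$ at $E_0$.

\emph{Step 1: Almost all points are good.} Let $y\ne x$, and work on the stack of bundles with flags at $x$ and $y$. The pullback of $\W$ to this stack descends along every fibration $\pi_{(x,a)}$. Modifications at $x$ and at $y$ are independent of each other. So, if we move a point along a fibre of $\pi_{(x,a)}$, the line of a given type at $y$ through that point keeps the same composition with $\pi_{(x,a)}$. The restriction of $\W$ to that line, therefore, does not change.

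Any bundle is trivial on $C\setminus\{x\}$ and can be turned into $E_0$ by finitely many such moves. Hence, $y$ is good, if $\W$ is trivial on the Hecke lines at $y$ which pass through $E_0$. For varying $y$, these lines form a family parameterized by $C\times G/B$. Triviality on $\Pe^1$ is an open condition, and it holds over $\{x\}\times G/B$. As $G/B$ is proper, it holds over a neighborhood of $x$.

Choose a non-empty finite set $\Sigma\subset C\setminus\{x_1,\dots,x_m\}$ outside of which all points are good. Let $S$ be the semilocal ring of $C$ at $\Sigma$. It is the union of the rings $\Oh(C\setminus Y)$, where $Y$ runs over the non-empty finite subsets of $C\setminus\Sigma$.

\emph{Step 2: A representation of $G(S)$.} For such a set $Y$, the product $\Gr_Y$ of the affine Gra\ss mannians at the points of $Y$ classifies pairs $(E,\tau)$, where $\tau\colon E_0\lra E$ is an isomorphism over $C\setminus Y$. Its Schubert varieties are normal (\cite{Fal}, Theorem~8), and they are birational images of Bott--Samelson varieties. By Lemma~\ref{BS} and the projection formula, $\W$ is trivial on each of them. Normalize the trivializations at the base point. We obtain isomorphisms
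$$
h(E,\tau)\colon\ W\lra\W_E .
$$
They depend algebraically on $(E,\tau)$ in families over reduced varieties, and they do not change when $Y$ is enlarged.

For $\gamma\in G(\Oh(C\setminus Y))$, the map $(E,\tau)\lma h(E,\tau)^{-1}h(E,\tau\gamma)$ is a morphism from each Schubert variety to $\GL(W)$. So, it is a constant $\varrho(\gamma)$, and
\begin{equation}\label{rule}
h(E,\tau\gamma)\quad=\quad h(E,\tau)\circ\varrho(\gamma).
\end{equation}
This defines a homomorphism $\varrho\colon G(S)\lra\GL(W)$. Since $\varrho(\gamma)=h(E_0,\gamma)$, it is a morphism on every family of elements of $G(\Oh(C\setminus Y))$ which is parameterized by a reduced variety.

\emph{Step 3: The kernel of $\varrho$.} For a root $\beta$, set
$$
K_\beta\quad:=\quad\bigl\{\,a\in S\,\big|\,\varrho(u_\beta(a))=1\,\bigr\}.
$$
Conjugation with $\beta^\vee(S^\times)$ shows that this additive group is a module over the subring $S'\subset S$ generated by the squares of the units. The ring $S'$ contains $k$ and has infinite dimension over $k$.

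A finite dimensional subspace of $S$ which meets $K_\beta$ only in zero admits an injective morphism to $\GL(W)$. Thus, $S/K_\beta$ has dimension at most $(\dim W)^2$, and it is annihilated by a non-zero element of $S'$. We may, therefore, choose $f\neq 0$ in the Jacobson radical of $S$ with $fS\subset K_\beta$ for all $\beta$.

For $a,a'\in fS$, we have the identity
$$
u_\beta(a)\,u_{-\beta}(a')\ =\ u_{-\beta}\Bigl(\frac{a'}{1+aa'}\Bigr)\,\beta^\vee(1+aa')\,u_\beta\Bigl(\frac{a}{1+aa'}\Bigr).
$$
So, $\varrho$ is trivial on $\beta^\vee(1+f^2S)$. An element of $G(S)$ which is congruent to $1$ modulo $f^2$ lies in the big cell. As $G$ is simply connected, it is a product of elements of the groups $u_\beta(f^2S)$ and $\beta^\vee(1+f^2S)$. Hence, it lies in the kernel of $\varrho$.

Set $D:=\Spec(S/f^2S)$, and choose a $k$-linear section of $S\lra\Oh_D$. Recall that $\beta^\vee(t)=w_\beta(t)w_\beta(1)^{-1}$ with $w_\beta(t)=u_\beta(t)u_{-\beta}(-t^{-1})u_\beta(t)$. So, on the big cell of the connected algebraic group $G(\Oh_D)$, an element is a fixed product of root elements whose arguments are regular functions with values in $\Oh_D$. Lifting the arguments with the linear section, we lift the big cell to an algebraic family in $G(\Oh(C\setminus Y))$, for a suitable $Y$. It follows that $G(S)\lra G(\Oh_D)$ is surjective. It also follows that the induced homomorphism $G(\Oh_D)\lra\GL(W)$ is a morphism on the big cell, and then, by translation, everywhere.

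\emph{Step 4: Conclusion.} Let $\mathcal T$ be the tautological bundle of this representation. A trivialization $\tau$ of $E$ over $C\setminus\{x\}$ gives an isomorphism $h'(E,\tau)\colon W\lra\mathcal T_E$ which also satisfies (\ref{rule}). So, $h'\circ h^{-1}\colon\W_E\lra\mathcal T_E$ does not depend on $\tau$. By \cite{DS}, Theorem~3, the stack $\Bun_G(C)$ is covered by charts on which $\tau$ exists for the whole family. On these, $h'\circ h^{-1}$ is an isomorphism of vector bundles. The fibre products of the charts are reduced, so the isomorphisms glue to $\W\cong\mathcal T$.
\end{proof}

\subsection{The fibre at the trivial bundle}
We now prove the vanishing in Part i), and Part ii). By Kempf's vanishing theorem, $Rb_*\L$ is a vector bundle $\V$, and its fibre at $E_0$ is the $G$-module $\St^{\otimes m}$. From $F\circ b=b\circ F$ and $Rb_*\Oh_\X=\Oh$, we get
$$
R^iF_*\V\quad\cong\quad\W^i .
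$$
The morphism $F$ is flat, and the structure sheaf of a point on a chart has a finite free resolution. So, the derived fibre of $RF_*\V$ at $E_0$ is the cohomology of $\V$ on the fibre of $F$ over $E_0$. All the $\W^i$ are locally free, whence
$$
\W^i_{E_0}\quad\cong\quad H^i\bigl(F^{-1}(E_0),\V\bigr).
$$

To compute this, write $\Bun_G(C)=[\mathcal U/G]$, where $\mathcal U$ classifies bundles with a framing at $x_1$. The framed trivial bundle $u\in\mathcal U$ has trivial automorphism group scheme and is fixed by $G$. Its tangent space is $\mathfrak g\otimes H^1(\Oh_C(-x_1))\cong\mathfrak g^{\oplus g}$, with $\mathfrak g$ the Lie algebra of $G$. Set $R:=\widehat\Oh_{\mathcal U,u}/\m_u^{[q]}$. The fibre of $F$ over $E_0$ is $[\Spec R/G_e]$. If $M$ is the $G$-module of sections of $\V$ over $\Spec R$, then
$$
\W^i_{E_0}\quad\cong\quad H^i(G_e,M),
$$
where the automorphism group $G$ of $E_0$ acts on the right hand side as $G/G_e$. In particular, the weights on the left are those on the right divided by $q$.

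The $\m_u$-adic filtration of $M$ has the graded pieces $\St^{\otimes m}\otimes{\rm gr}^jR$. Since $m\ge1$, they are injective over $G_e$. Therefore, the fibre of $\W^i$ at $E_0$ vanishes for $i>0$. As $\W^i$ is a vector bundle on a connected stack, it is zero. This completes the proof of Part i).

By injectivity, $M^{G_e}$ has the same character as $(\St\otimes N_0)^{G_e}$, where $N_0:=\St^{\otimes(m-1)}\otimes{\rm gr}\,R$. The algebra ${\rm gr}\,R$ is the symmetric algebra of $(\mathfrak g^*)^{\oplus g}$ modulo the $q$-th powers of the linear forms, so
$$
\ch R\quad=\quad\Bigl(q^{\rk G}\prod_{\beta}\frac{1-e^{q\beta}}{1-e^{\beta}}\Bigr)^{g}\quad=\quad q^{\,g\cdot\rk G}\,\sigma^{2g},
$$
the product being taken over all roots. The functor $(\St\otimes-)^{G_e}$ is exact on $G$-modules. So, the character of its value depends only on the character of its argument. If $2g-2+m\ge0$, we may thus replace $N_0$ by $\St\otimes N$, where $N$ is the direct sum of $q^{\,g\cdot\rk G}$ copies of $\St^{\otimes(2g-2+m)}$. Lemma~\ref{contr} now gives $\ch W=\varphi_q(\ch N)$, which is Part ii).\qed

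\begin{Ex}
Let $G=\SL_2$ and $p$ be odd. Write characters as Laurent polynomials in $t$, where $T=\{{\rm diag}(t,t^{-1})\}$. For $g=0$ and $m=5$, we find
$$
\ch W\quad=\quad\frac{q^2+1}{2}+\frac{q^2-1}{8}\,(t+t^{-1})^2,
$$
so that $W$ is not trivial. For general $g$ and $m$, the value of $\ch W$ at $t=\sqrt{-1}$ is
$$
q^{g-1}\sum_{t^q=\sqrt{-1}}\sigma(t)^{2g-2+m}\quad=\quad q^{g-1}\sum_{j=1}^{2q-1}\frac{\sin(j\pi/2)^m}{\sin(j\pi/2q)^{2g-2+m}} .
$$
This is the Verlinde number for the level $2q-2$ and $m$ weights equal to $q-1$, which are the level and the weights of $\L$.
\end{Ex}

\subsection{Singularities of divisors}
The next theorem applies to both stacks of Example~\ref{ex}, over any reduced curve. Part iii) of the Main Theorem is a case of its first assertion. Part iv) follows from its second assertion and Lemma~\ref{prime}, if we choose a single marked point.

\begin{Thm}\label{sing}
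Let $\X$ carry a system of lines.

{\rm i)} Let $s\ne0$ be a section of a line bundle $\mathcal M$. If $d_\alpha(\mathcal M)<q$ for all $\alpha$, then $s\notin\m_z^{[q]}$ for every point $z$. If $d_\alpha(\mathcal M)\le\ell$ for all $\alpha$, with $\ell\ge1$, the $F$-pure threshold of $s$ is at least $1/\ell$ everywhere.

{\rm ii)} A prime divisor $\Theta$ with $d_\alpha(\Theta)\le1$ for all $\alpha$ is strongly $F$-regular.
\end{Thm}
\begin{proof}
Given a fibre of $\pi_\alpha$, choose a chart $U\lra\X_\alpha$ and a point $u\in U$ below it. We may assume that $\X\times_{\X_\alpha}U=U\times\Pe^1$ and that the line bundle under consideration becomes $\Oh_{\Pe^1}(d)$. A section is then a binary form of degree $d$ with coefficients in $\Oh(U)$. The ideal of its coefficients does not depend on the coordinates on $\Pe^1$.

Ad i): Let $z$ be a point of $\{u\}\times\Pe^1$, and choose an affine coordinate $t$ on $\Pe^1$ which vanishes at $z$. Write $s=\sum_{j=0}^ds_jt^j$. We have $\m_z^{[q]}=(\m_u^{[q]},t^q)$ and $d<q$. Therefore,
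\begin{equation}\label{coef}
s\in\m_z^{[q]}\quad\Longleftrightarrow\quad(s_0,\dots,s_d)\subset\m_u^{[q]}.
\end{equation}
The condition on the right is the same for all points $z$ of the line. So, the set of points with $s\in\m_z^{[q]}$ is saturated. It misses the points where $s$ does not vanish, and it is empty, by \ref{sat}. For the second statement, apply the first one to $s^{\lfloor(q-1)/\ell\rfloor}$ and let $q$ tend to infinity.

Ad ii): By \ref{sat}, it suffices to show that the set $Z$ of those points of $\Theta$ where $\Theta$ is not strongly $F$-regular is saturated. If $d_\alpha(\Theta)=0$, the divisor is a pullback from $\X_\alpha$, and $Z$ is a union of fibres of $\pi_\alpha$.

If $d_\alpha(\Theta)=1$, the divisor is defined on $U\times\Pe^1$ by a linear form. Let $I$ be the ideal of its two coefficients, and fix a non-zero element $c\in I$. Away from the zeros of $I$, the divisor is a section of $U\times\Pe^1\lra U$, and so it is smooth. Thus, we may assume $I\subset\m_u$. Since $\Theta$ is prime and dominates $\X_\alpha$, each of its components in $U\times\Pe^1$ dominates $U$, and $c$ vanishes on none of them. So, Proposition~\ref{Glass} applies with this $c$ at every point $z$ of $\{u\}\times\Pe^1$.

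With $t$ as before, write the equation as $f=a+a't$, so that $I=(a,a')$. The binomial coefficients $\binom{q-1}{j}$ are congruent to $(-1)^j$ modulo $p$, whence
$$
cf^{q-1}\quad=\quad\sum_{j=0}^{q-1}(-1)^j\,c\,a^{q-1-j}a'^j\,t^j .
$$
By (\ref{coef}), $z$ lies outside $Z$, if and only if $c\cdot I^{q-1}\not\subset\m_u^{[q]}$ for some $q$. Again, this does not depend on $z$.
\end{proof}

\section{The theta divisor of the Hilbert compactification}
In this section, the ground field is $\C$.

\subsection{Divisors of degree at most one}
We need the following complex version of Theorem~\ref{sing}. Our terminology for singularities of pairs is that of \cite{KM}.

\begin{Prop}\label{zero}
Let $\X$ carry a system of lines, and let $\Theta$ be an effective divisor with $d_\alpha(\Theta)\le1$ for all $\alpha$. Then, $(\X,\Theta)$ is log canonical. If $\Theta$ is prime, the pair is purely log terminal.
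\end{Prop}
\begin{proof}
We show that the locus where the assertion fails is saturated. There is nothing to prove for the fibrations with $d_\alpha(\Theta)=0$. Otherwise, take $U$ and $I$ as in the proof of \ref{sing}. Let $\mu\colon U'\lra U$ be a log resolution of $I$, with $I\cdot\Oh_{U'}=\Oh_{U'}(-A)$. The pullback of $\Theta$ to $U'\times\Pe^1$ is $\Theta'+A\times\Pe^1$, where $\Theta'$ is a section over $U'$. So, $\mu\times{\rm id}$ is a log resolution of $\Theta$.

Apart from $\Theta'$, all the divisors which occur have the form $A_j\times\Pe^1$. The pair fails to be log canonical exactly along the images of those which have discrepancy less than $-1$. If $\Theta$ is prime, all the $A_j$ are exceptional, and the pair fails to be purely log terminal exactly along the images of those which have discrepancy at most $-1$. Both loci are unions of lines.
\end{proof}

\subsection{Non-vanishing of the theta function}
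Fix $g\ge2$ and $r\ge2$. Let $\mathfrak V$ be the smooth stack of pairs $(C,\E)$, where $C$ is a semistable curve of genus $g$ and $\E$ is a vector bundle of rank $r$ with $\chi(\E)=0$. The singular curves form a normal crossing divisor $\partial$. The inverse of the determinant of cohomology has a canonical section $\vartheta$, which vanishes exactly where $H^0(\E)\ne0$. Let $\Theta$ be its zero scheme.

The stack $\mathcal{HC}:=\mathcal{HC}^{\rm ss}_{g/0/r}$ of H-semistable pairs is an open substack of $\mathfrak V$, and the Hilbert compactification is the associated GIT quotient \cite{Sch}. We use only one property of an H-semistable pair. If $\pi\colon C\lra C'$ is the map to the stable model, then $\pi_*\E$ is a semistable sheaf of Euler characteristic zero.

\begin{Lem}\label{nonvan}
Let $(C,\E)$ be H-semistable and $\Lambda:=\det\E$. Then, $\vartheta$ is not identically zero on $\Bun_{r,\Lambda}(C)$.
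\end{Lem}
\begin{proof}
Let $Y\subset C$ be a subcurve and $\mathcal K$ the kernel of $\E\lra\E_{|Y}$. Semistability gives $\chi(\mathcal K)\le\chi(\pi_*\mathcal K)\le0$, so that $\chi(\E_{|Y})\ge0$. Let $C_v$ be the normalizations of the components of $C$, and let $n_v$ be the Euler characteristic of the pullback of $\E$ to $C_v$. Our inequality reads
$$
\sum_{v\in Y}n_v\quad\ge\quad r\cdot\#\{\hbox{nodes of $Y$}\},
$$
and equality holds for $Y=C$. Take $r$ numbered copies of every node. By Hall's marriage theorem, we can assign to each copy one of the two branches of the node, in such a way that $C_v$ is used exactly $n_v$ times.

Fix $j\in\{1,\dots,r\}$. We construct a line bundle without sections, as in \cite{Be}, Lemma~2.1. For a node $N$, let $P_N$ be the point of the normalization $\widetilde C$ which is assigned to its $j$-th copy, and let $Q_N$ be the other point above $N$. Choose a line bundle $M$ on $\widetilde C$ with $H^0(M)=H^1(M)=0$, and set $\widetilde L:=M(\sum_NP_N)$. Evaluation at the points $P_N$ is bijective on $H^0(\widetilde L)$. After trivializing the fibres, consider the equations
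$$
s(P_N)\quad=\quad t_N\cdot s(Q_N),\qquad s\in H^0(\widetilde L).
$$
They have only the zero solution when all $t_N$ vanish, and hence also for general non-zero $t_N$. Gluing with such $t_N$ gives a line bundle on $C$ without sections. Let $\underline d_j$ be its multidegree. A general line bundle of that multidegree has no sections either.

By the choice of the assignment, $\underline d_1+\dots+\underline d_r$ is the multidegree of $\Lambda$. The tuples $(L_1,\dots,L_r)$ with these multidegrees and with $L_1\otimes\dots\otimes L_r\cong\Lambda$ form an irreducible variety. As $r\ge2$, it surjects onto each ${\rm Pic}^{\underline d_j}(C)$. For a general tuple, $L_1\oplus\dots\oplus L_r$ has no sections.
\end{proof}

\subsection{Log canonicity}

\begin{Thm}\label{HC}
Let $g\ge2$ and $r\ge2$.

{\rm i)} The pair $(\mathcal{HC},\partial+\Theta)$ is log canonical.

{\rm ii)} The divisor $\Theta\subset\mathcal{HC}$ is normal and has canonical singularities. Its image in the Hilbert compactification has rational singularities.
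\end{Thm}
\begin{proof}
Let $\mathfrak P$ be the stack of semistable curves with a line bundle. It is smooth over the stack of semistable curves. The morphism $\det\colon\mathfrak V\lra\mathfrak P$ is smooth, because $H^2$ vanishes on a curve, and its fibres are the stacks $\Bun_{r,\Lambda}(C)$.

Fix an H-semistable pair $(C,\E)$ with determinant $\Lambda$. By Lemma~\ref{nonvan}, $\Theta$ restricts to a divisor $\Theta_0$ on $\Bun_{r,\Lambda}(C)$. Mark one smooth point on every component of $C$, and pull $\Theta_0$ back to the stack of Example~\ref{ex} ii). It has degree one on the lines along which $\E=\E_0$ moves, because $\E_0/\E_{-1}$ is the bundle $\Oh_{\Pe^1}(-1)$ there. It has degree zero on the other lines. By Proposition~\ref{zero}, the pair $(\Bun_{r,\Lambda}(C),\Theta_0)$ is log canonical.

Choose a chart of $\mathfrak P$ at $(C,\Lambda)$ with local coordinates $t_1,\dots,t_n$, such that the boundary is given by $t_1\cdots t_\delta=0$. Choose a chart $U$ of $\mathfrak V$ at $(C,\E)$ which is smooth over it. The locus $t_1=\dots=t_n=0$ in $U$ is a chart of $\Bun_{r,\Lambda}(C)$. Applying inversion of adjunction \cite{Kaw} $n$ times, we find that $(U,\Theta+\sum_{i=1}^n{\rm div}(t_i))$ is log canonical near this locus. This proves i).

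If $C$ is smooth, $\Theta_0$ is prime, by Lemma~\ref{prime}. So, the pair on the fibre is purely log terminal. For a divisor in a smooth variety, this is equivalent to the divisor having rational singularities, and also to its having canonical singularities (\cite{KM}, Theorem~5.50 and Corollary~5.24). Rational singularities deform \cite{El}. Hence, $(\mathcal{HC},\Theta)$ is purely log terminal away from $\partial$.

If an exceptional divisor over a chart has its centre in $\partial$, its discrepancy for $\Theta$ exceeds its discrepancy for $\partial+\Theta$ by at least one. By i), it is non-negative. Thus, $(\mathcal{HC},\Theta)$ is purely log terminal everywhere, and the first assertion of ii) follows. The second one follows from Boutot's theorem \cite{Bou} that rational singularities pass to good quotients by reductive groups.
\end{proof}

\begin{Rem}
The anticanonical bundle of $\X$ has degree two on all lines. So, Theorem~\ref{sing} bounds the thresholds of anticanonical $\mathbb Q$-divisors on $\X$ from below by $1/2$. A bound of this size falls short of what Tian's criterion for the existence of a K\"ahler--Einstein metric requires. The K-stability of the moduli spaces of bundles, which is the subject of \cite{K2} in rank two, is not decided by the results of this paper.
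\end{Rem}

\end{document}
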